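\documentclass[twoside,letterpaper,11pt]{amsart}

\usepackage{amsmath,amsthm,amssymb}

\newtheorem{teo}{Theorem}[section]
\newtheorem{defi}[teo]{Definition}
\newtheorem{lema}[teo]{Lemma}
\newtheorem{prop}[teo]{Proposition}
\newtheorem{cor}[teo]{Corollary}
\newtheorem{claim}[teo]{Claim}
\newtheorem{exe}[teo]{Example}

\newcommand{\p}{\noindent{\bf Proof. }}
\newcommand{\cua}{\hfill${\blacksquare}$\medskip}
\newcommand{\ot}{\otimes}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\A}{{\mathbb A}}
\newcommand{\V}{{\mathbb V}}
\newcommand{\Gm}{{\mathbb G}_m}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\U}{{\mathcal U}}
\newcommand{\wR}{\widetilde R}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Pic}{\bf Pic}
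\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\Trd}{Trd}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Inj}{Inj}

\title[Galois splitting of \'etale cohomology]{Galois splitting of \'etale cohomology over commutative rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $R$ be a commutative ring in which some positive integer lies in all but finitely many maximal ideals. We prove that every \'etale cohomology class of $R$ of degree at least two, with coefficients in any torsion sheaf, is split by a Galois extension. In particular, every local ring is a $K(\pi,1)$, and for regular $R$ the Chase-Harrison-Rosenberg sequence of the separable closure continues in all degrees.
\end{abstract}

\maketitle

\section{Introduction}

Galois cohomology of commutative rings goes back to M.~Auslander and O.~Goldman \cite{AG} and to S.~U.~Chase, D.~K.~Harrison and A.~Rosenberg \cite{CHR}. Its basic tool is the seven term exact sequence of \cite{CHR}, which ties the low degree cohomology of a Galois group to Picard groups and to a relative Brauer group. For the partial Galois extensions of \cite{DFP}, the maps of such a sequence were constructed by M.~Dokuchaev, A.~Paques and H.~Pinedo in \cite{DPP}, and exactness was proved in \cite{DPPR}. Further versions can be found in \cite{DR}, \cite{DPR} and \cite{AnG}.

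These sequences describe only what is split by the given extension, and they stop in degree three. Over a field nothing is lost in this way, since every class of positive degree is split by some Galois extension. Over a ring one has to ask how much of the \'etale cohomology can be reached by Galois extensions at all. Partial actions do not change this question, because a partial Galois extension is finite \'etale, and hence maps to an ordinary Galois extension. A connected ring whose \'etale cohomology with finite locally constant coefficients agrees with its Galois cohomology is called a $K(\pi,1)$.

M.~Artin proved that a smooth variety in characteristic zero has a basis of $K(\pi,1)$ open sets \cite[XI]{SGA4}. Results of the same kind for generic fibres are basic in $p$-adic Hodge theory, by the work of G.~Faltings \cite{Fa} and P.~Scholze \cite{Scho}. P.~Achinger \cite{Ach} showed that every connected affine scheme of characteristic $p$ is a $K(\pi,1)$, and extended this to rings which are henselian along $p$. Without henselization, the results in mixed characteristic that we know of are confined to small dimension. They include those of A.~Schmidt \cite{Schm} on number rings and of K.~H\"ubner \cite{Hu} on \'etale neighbourhoods on arithmetic surfaces.

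The aim of this article is a splitting theorem with no hypothesis on dimension, singularities, roots of unity or completeness, and with arbitrary torsion sheaves as coefficients. We call a commutative ring \emph{admissible} if some positive integer lies in all but finitely many of its maximal ideals. Semilocal rings are admissible, as are rings of positive characteristic and rings with a prime number in the Jacobson radical.

\begin{teo}\label{main}
Let $R$ be an admissible ring, $\cF$ a torsion sheaf on the \'etale site of $\Spec R$ and $n\geq 2$. Then every class in $H^n(R,\cF)$ is split by a Galois extension of $R$ with finite group.
\end{teo}

Thus the separable closure $\wR$ of a connected admissible ring has \'etale cohomological dimension at most one. We deduce the following, where $\pi$ is the Galois group of $\wR$ over $R$.
\begin{itemize}
\item Every connected admissible ring, and in particular every local ring, is a $K(\pi,1)$.
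\item If $R$ is also regular, then the seven term sequence of $\wR$ over $R$ is the beginning of an infinite exact sequence
$$\cdots\to H^n(\pi,\U(\wR))\to H^n(R,\Gm)\to H^{n-1}(\pi,\Pic(\wR))\to H^{n+1}(\pi,\U(\wR))\to\cdots.$$
\item For any connected finite $R$-algebra $S$, the kernel of $\pi_1(S)\to\pi_1(R)$ is a projective profinite group.
\end{itemize}
As far as we know, the first assertion is new for local rings of mixed characteristic. For sheaves which are not locally constant, Theorem~\ref{main} seems to be new in equal characteristic as well, where it strengthens Achinger's theorem. Rings of $S$-integers with finite $S$ are not admissible, and we prove nothing about them.

Allowing all torsion sheaves makes it possible to shift dimensions. As in the criterion for a field to have dimension at most one \cite[II.3]{Se}, everything then comes down to degree two over finite $R$-algebras $S$. The difficulty is that $S$ may be ramified over $R$, while the splitting extension must be \'etale over $R$ itself.

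Section~\ref{prelim} collects the results which we quote, and Section~\ref{red} gives the reduction to degree two. Semilocal rings are treated in Section~\ref{semi} by means of reduced norms, and rings of prime characteristic in Section~\ref{charp} by means of a family of wildly ramified curves. The proof of Theorem~\ref{main} is completed in Section~\ref{rad}. Section~\ref{cons} contains the consequences, together with examples which show the limits of the theorem.

All rings other than Azumaya algebras and matrix rings are commutative with identity. We write $\U(R)$ for the group of units of $R$ and $J(R)$ for its Jacobson radical, and an unadorned $\ot$ is taken over $R$. Sheaves are abelian sheaves on the small \'etale site, $H^n(R,\cF)$ is the \'etale cohomology of $\Spec R$, and pullbacks are usually omitted from the notation. An $R$-algebra $R'$ \emph{splits} a class of $H^n(R,\cF)$ if the image of the class in $H^n(R',\cF)$ is zero.

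\section{Preliminaries}\label{prelim}

\subsection{Covers and Galois extensions}

By a \emph{cover} of $R$ we mean a faithfully flat finite \'etale $R$-algebra. A Galois extension with finite group $G$, in the sense of \cite{CHR}, is a cover whose spectrum is a $G$-torsor. A ring $R'$ \emph{trivializes} a cover $B$ if $\Spec(B\ot R')$ is constant over each part of a finite partition of $\Spec R'$ into open sets. In this case there is an $R$-algebra homomorphism $B\to R'$.

Every cover is trivialized by a Galois extension. For a cover of constant rank $m$ one takes the $S_m$-torsor of orderings of its sheets, and in general one uses a product of symmetric groups. Hence a class is split by a Galois extension as soon as it is split by a cover.

If $R$ is connected, then its separable closure $\wR$ is the union of its connected Galois extensions, and $\pi_1(R)$ is the Galois group of $\wR$ over $R$.

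\subsection{\'Etale cohomology}

We use freely the following facts from \cite[VII--IX]{SGA4}. Cohomology commutes with filtered colimits of rings and of sheaves. Covers and constructible sheaves over a filtered colimit of rings are defined at a finite stage. A torsion sheaf is a filtered colimit of constructible ones. Direct image under a finite morphism is exact and commutes with base change. We also recall from \cite[X.5.1]{SGA4} that
\begin{equation}\label{cdp}
H^2(R,\cF)=0\quad\text{if $R$ is a noetherian $\F_p$-algebra and $p\cF=0$.}
\end{equation}

\begin{teo}[Gabber \cite{Ga1}]\label{gabber}
For every ring $R$, the Brauer group $\Br(R)$ of Azumaya algebras is the torsion subgroup of $H^2(R,\Gm)$.
\end{teo}

\begin{teo}\label{hensel}
Let $(R,I)$ be a henselian pair.
\begin{itemize}
\item[(i)] {\rm (\cite{Ga2})} $H^n(R,\cF)\cong H^n(R/I,\cF)$ for all $n$ and all torsion sheaves $\cF$.
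\item[(ii)] {\rm (\cite{St}, \cite[\S 2.1]{BC})} $\Pic(R)\cong\Pic(R/I)$ and $\Br(R)\cong\Br(R/I)$.
\item[(iii)] {\rm (\cite[Tag 09XI]{Stacks})} Any pair $(R',I')$ with $I'\cong I$ as rings without identity is henselian.
\end{itemize}
\end{teo}

The next theorem will be needed only for $n=2$.

\begin{teo}[Achinger \cite{Ach}]\label{achinger}
If $R$ is a connected $\F_p$-algebra and $M$ is a finite $\pi_1(R)$-module, then $H^n(\pi_1(R),M)\cong H^n(R,M)$ for all $n$.
\end{teo}

\begin{teo}[Deligne, Laumon \cite{La}]\label{DL}
Let $R$ be a finitely generated $\F_p$-algebra, $\ell\neq p$ a prime, $h\colon\A^1_R\to\Spec R$ the projection, and $\cL$ a locally constant sheaf of $\F_\ell$-vector spaces of constant finite rank on $\A^1_R$. Suppose that the Swan conductor of $\cL$ at $\infty$ is the same on all geometric fibres. Then $R^0h_*\cL$ and $R^1h_*\cL$ are locally constant and constructible, and $R^ih_*\cL=0$ for $i\geq2$.
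\end{teo}

Local constancy is proved for $R^ih_!$ in \cite[2.1.1, 2.1.2]{La}. The form above follows by applying this to the dual of $\cL$ and using Poincar\'e duality, since $R^0h_!$ vanishes.

\subsection{Effaceable sheaves}

\begin{defi}
A sheaf $\cF$ on $\Spec R$ is $n$-effaceable if, for every cover $R'$ of $R$, each class in $H^n(R',\cF)$ is split by a cover of $R'$.
\end{defi}

Direct summands and filtered colimits of $n$-effaceable sheaves are $n$-effaceable. So are extensions: one first splits the image of a class in the quotient, then lifts the class to the subsheaf and splits the lift.

\section{On the reduction to degree two}\label{red}

We consider two conditions on a ring $R$.

\begin{itemize}
\item[(L)] For every ideal $I$ of $R$ and every cover $B$ of $R/I$, there are a cover $R'$ of $R$ and an $R/I$-algebra homomorphism $B\to R'/IR'$.
\item[(S)] Let $f\in R[t]$ be monic, $\ell$ a prime, and $a\in R$ a nonzerodivisor such that $\ell$ and $f(0)$ are invertible in $R[1/a]$. Put $S=R[t]/(f)$ and let $j\colon\Spec S[1/a]\to\Spec S$ be the inclusion. Then each class in $H^2(S,j_!\mu_\ell)$ is split by $S\ot R'$ for some cover $R'$ of $R$.
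\end{itemize}

\begin{prop}\label{reduction}
Let $\cR$ be a class of noetherian rings which contains all finite algebras over its members. Suppose that every member of $\cR$ satisfies {\rm (L)} and {\rm (S)}. Then every torsion sheaf over a member of $\cR$ is $n$-effaceable for all $n\geq2$.
\end{prop}

\p We begin with $n=2$. Let $R\in\cR$. By noetherian induction we may assume that the assertion holds for $R/I$ whenever $I\neq0$. Condition (L), applied to the covers of $R$, then shows that
\begin{equation}\label{supp}
\text{a torsion sheaf supported on $V(I)$, with $I\neq0$, is $2$-effaceable over $R$.}
\end{equation}
If $R$ has nonzero elements $a,b$ with $ab=0$, then every sheaf is an extension of one supported on $V(a)$ by one supported on $V(b)$, and we are done. So let $R$ be a domain, with field of fractions $K$.

It is enough to consider a constructible sheaf $\cF$ killed by a prime $\ell$. By \eqref{cdp} we may assume that $\ell\neq0$ in $R$. Choose a finite Galois extension of $K$ over which $\mu_\ell$ and the generic fibre of $\cF$ become constant, and let $E$ be the fixed field of a Sylow $\ell$-subgroup. Then $[E:K]$ is prime to $\ell$, and $\cF_E$ has a filtration with quotients isomorphic to $\mu_\ell$. Write $E=K(\theta)$ with $\theta\neq0$, scaled so that its minimal polynomial $f$ lies in $R[t]$. Put $S=R[t]/(f)$ and let $q\colon\Spec S\to\Spec R$ be the structure map.

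Choose $a\neq0$ in $R$ such that $\ell f(0)$ is invertible on $U=\Spec R[1/a]$, the map $q$ is \'etale over $U$, the sheaf $\cL=\cF|_U$ is locally constant, and the above filtration extends to $q^*\cL$. Denote by $j$ the inclusions of both $U$ and $q^{-1}(U)$.

By (S), applied to the covers of $R$, the sheaf $q_*j_!\mu_\ell$ is $2$-effaceable. Hence so is the iterated extension $q_*j_!q^*\cL=j_!q_*q^*\cL$. The trace exhibits $j_!\cL$ as a direct summand of this sheaf, because $[E:K]$ is prime to $\ell$. Finally, $\cF/j_!\cL$ is supported on $V(a)$, so that $\cF$ is $2$-effaceable by \eqref{supp}.

Now let $n\geq3$ and argue by induction on $n$. We may assume that $\cF$ is killed by a positive integer $m$. Embed $\cF$ in an injective sheaf $\mathcal I$ of $\Z/m$-modules. For each cover $R'$, the connecting map $H^{n-1}(R',\mathcal I/\cF)\to H^n(R',\cF)$ is surjective. Since $\mathcal I/\cF$ is a torsion sheaf, it is $(n-1)$-effaceable, and therefore $\cF$ is $n$-effaceable. \cua

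\section{Determinantal covers and semilocal rings}\label{semi}

In this section $R$ is semilocal. We shall use that every finite $R$-algebra $S$ is semilocal. In particular, $\Pic(S)=0$ and $\U(S)\to\U(S/I)$ is surjective for each ideal $I$.

\subsection{Lifting points and covers}

\begin{lema}\label{points}
Let $W\subseteq\A^r_R$ be an open subscheme which meets every closed fibre. Then $W$ has a point over some cover of $R$.
\end{lema}

\p For any $m\geq 1$, the Chinese remainder theorem gives a monic $g\in R[x]$ of degree $m$ which is separable over all residue fields at maximal ideals, and irreducible over the finite ones. Then $R[x]/(g)$ is a cover whose residue fields at maximal ideals have at least $2^m$ elements.

Each closed fibre of $W$ contains the nonvanishing locus of a nonzero polynomial. Take $2^m$ larger than the degrees of these polynomials. Over the resulting cover, each closed fibre of $W$ has a rational point. These points lift simultaneously to a section of $\A^r$, and this section lies in $W$ because its closed points do. \cua

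\begin{lema}\label{Lsemi}
A semilocal ring satisfies {\rm (L)}.
\end{lema}

\p Replacing $B$ by a Galois extension which trivializes it, we may assume that $B$ is free of rank $m$ over $R/I$. The condition that $1,b,\dots,b^{m-1}$ be a basis of $B$ is the invertibility of a polynomial in the coordinates of $b$. This polynomial is nonzero modulo each maximal ideal, since the geometric fibres of $B$ are generated by one element. After enlarging the residue fields of $R$ as in the previous proof, we can therefore write $B=(R/I)[x]/(\bar g)$ with $\bar g$ monic and separable.

Lift $\bar g$ to a monic $g\in R[x]$ which is also separable modulo the maximal ideals not containing $I$. Then $R'=R[x]/(g)$ is a cover with $R'/IR'=B$. \cua

\subsection{Splitting an Azumaya algebra from the base}

The following estimate for the jet schemes of the determinant is of a familiar kind (compare \cite{Mu}). We include the short proof.

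\begin{lema}\label{jets}
Let $k$ be an algebraically closed field, $\Lambda_e=k[t]/(t^e)$ with $e\geq 1$, and $1\leq r\leq n$. In the affine $k$-space $M_n(\Lambda_e)$, the set of matrices $X$ such that $\det X=0$ and $X(0)$ has corank $r$ is of codimension at least $e+r^2-r$. In particular, the locus $\det X=0$ has codimension at least $e$.
\end{lema}

\p We use induction on $e$, for all $n$ at once. It suffices to work on the open set where the upper left block $X_{11}$ of size $n-r$ is invertible. There we can take as coordinates the blocks $X_{11},X_{12},X_{21}$ and $Y=X_{22}-X_{21}X_{11}^{-1}X_{12}$. The corank of $X(0)$ is $r$ exactly when $Y(0)=0$, which gives $r^2$ conditions. This is enough if $r\geq e$.

If $r<e$, write $Y=tY'$ with $Y'\in M_r(\Lambda_{e-1})$. Then $\det X=0$ if and only if $\det Y'=0$ in $\Lambda_{e-r}$. By induction, this raises the codimension by at least $e-r$. \cua

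\begin{prop}\label{key}
Let $f\in R[t]$ be monic of degree $d\geq1$, let $S=R[t]/(f)$, and let $A$ be an Azumaya $S$-algebra. Then there is a cover $R'$ of $R$ such that $A\ot R'$ is trivial in $\Br(S\ot R')$.
\end{prop}

\p After passing to matrix algebras on the components of $\Spec S$, we may assume that $A$ has constant degree $n\geq2$. Then $A$ is a free $R$-module. Let $V$ be the affine space over $R$ with $V(R')=A\ot R'$, and write
$$\Nrd(x)=\nu_0(x)+\nu_1(x)t+\dots+\nu_{d-1}(x)t^{d-1},$$
where the $\nu_i$ are forms of degree $n$ on $V$. Let $D\subseteq V$ be their scheme of common zeros.

Let $V^\circ\subseteq V$ consist of those $x$ whose reduced adjugate $x^\#$ is nonzero at every point of the corresponding fibre of $\Spec S$. This set is open, since $S$ is finite over $R$. The differential of $\Nrd$ at $x$ is the $S$-linear map $z\mapsto\Trd(x^\#z)$, which is surjective for $x\in V^\circ$. Hence the map $\nu=(\nu_0,\dots,\nu_{d-1})\colon V^\circ\to\A^d_R$ is smooth.

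Over an algebraically closed field $k$ we have $S\ot k\cong\prod_i\Lambda_{e_i}$ with $\sum e_i=d$, and $A\ot k\cong\prod_iM_n(\Lambda_{e_i})$. A point lies outside $V^\circ$ exactly when one of its components has corank at least $2$ at $t=0$. By Lemma~\ref{jets},
\begin{equation}\label{codim}
D\setminus V^\circ\text{ has codimension at least $d+2$ in each geometric fibre of $V$.}
\end{equation}

For a linear map $\lambda\colon\A^{d+1}\to V$, let $T_\lambda\subseteq{\mathbb P}^d$ be the subscheme defined by the $d$ forms $\nu_i\circ\lambda$. Call a pair $(\lambda,[y])$ with $[y]\in T_\lambda$ \emph{bad} if $\lambda(y)\notin V^\circ$, or if the Jacobian matrix of these forms has rank less than $d$ at $y$. The bad pairs form a closed subset of $V^{d+1}\times{\mathbb P}^d$. Thus the set $W$ of those $\lambda$ which belong to no bad pair is open in $V^{d+1}$.

\begin{claim}\label{nonempty}
The set $W$ meets every fibre of $V^{d+1}$ over $\Spec R$.
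\end{claim}

Work over an algebraically closed field and fix $[y]$. Then $\lambda$ is given by the vector $x=\lambda(y)$ and by the images $z_1,\dots,z_d$ of a basis of a complement to $y$. The condition $x\in D\setminus V^\circ$ has codimension greater than $d$ by \eqref{codim}. The condition $x\in D\cap V^\circ$ has codimension $d$. For such $x$ the differential $d\nu_x$ is surjective, so the linear dependence of the vectors $d\nu_x(z_i)$ is one further condition. Hence the $\lambda$ which form a bad pair with $[y]$ have codimension at least $d+1$. Since $[y]$ varies in a space of dimension $d$, the claim follows.

\smallskip

By Claim~\ref{nonempty} and Lemma~\ref{points}, after replacing $R$ by a cover we can choose $\lambda\in W(R)$. The $R$-scheme $T_\lambda$ is proper, and it is \'etale by the Jacobian criterion. Its fibres are nonempty, because $d$ forms on ${\mathbb P}^d$ have a common zero. So $T_\lambda=\Spec R'$ for a cover $R'$.

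Since $\Pic(R')=0$, the tautological point of ${\mathbb P}^d(R')$ comes from a vector $y\in R'^{\,d+1}$. The element $x=\lambda(y)$ of $A'=A\ot R'$ has $\Nrd(x)=0$, and $x^\#$ vanishes nowhere. Locally for the \'etale topology on $S\ot R'$, it is therefore a matrix with zero determinant and an invertible minor of size $n-1$. Such a matrix is equivalent to ${\rm diag}(1,\dots,1,0)$. Consequently, the right $A'$-module $A'/xA'$ is projective of rank $n$ over $S\ot R'$, and $A'^{\rm op}$ is its endomorphism algebra. \cua

\subsection{The passage to torsion sheaves}

\begin{lema}\label{inject}
Let $S$ be a semilocal ring, and let $a\in S$ be a nonzerodivisor such that the prime $\ell$ is invertible in $S[1/a]$. Let $j\colon\Spec S[1/a]\to\Spec S$ be the inclusion. Then the map $H^2(S,j_!\mu_\ell)\to H^2(S,\Gm)$ is injective.
\end{lema}

\p For $c\in S$, let $\cG_c\subseteq\Gm$ be the sheaf of units congruent to $1$ modulo $c$. The quotient $\Gm/\cG_c$ is the direct image of the sheaf of units of $S/(c)$. As $\U(S)\to\U(S/(c))$ is surjective and both rings have trivial Picard group, we get
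\begin{equation}\label{Gc}
H^1(S,\cG_c)=0\quad\text{and}\quad H^2(S,\cG_c)\hookrightarrow H^2(S,\Gm).
\end{equation}

There is a polynomial $h\in\Z[a][x]$ such that $(1+\ell ax)^\ell=1+\ell^2a(x+ah(x))$. We assert that the $\ell$-th power map gives an exact sequence
$$0\to j_!\mu_\ell\to\cG_{\ell a}\to\cG_{\ell^2a}\to0.$$
Over $S[1/a]$ this is the Kummer sequence. On the strictly henselian local ring at a point of $V(a)$, the map $x\mapsto x+ah(x)$ is bijective by Hensel's lemma. Moreover, $\ell$ divides a power of $a$, so that $\ell a$ and $\ell^2a$ are nonzerodivisors. Thus $\cG_{\ell a}\to\cG_{\ell^2a}$ is bijective on these stalks, which proves exactness. The lemma now follows from \eqref{Gc}. \cua

\begin{teo}\label{semiteo}
Theorem~{\rm\ref{main}} holds for semilocal rings.
\end{teo}

\p We check (S). By Theorem~\ref{gabber}, the image in $H^2(S,\Gm)$ of a class $\xi\in H^2(S,j_!\mu_\ell)$ is represented by an Azumaya algebra. Proposition~\ref{key} gives a cover $R'$ such that $S\ot R'$ splits this image. By Lemma~\ref{inject}, applied to $S\ot R'$, it also splits $\xi$.

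In view of Lemma~\ref{Lsemi}, Proposition~\ref{reduction} applies to the class of noetherian semilocal rings. An arbitrary semilocal ring is a filtered colimit of semilocalizations of its finitely generated subrings. A class with torsion coefficients comes from one of these rings, with coefficients in a constructible sheaf, and the theorem follows. \cua

\section{A family of curves and rings of prime characteristic}\label{charp}

In this section $R$ is an $\F_p$-algebra. We shall map $\Spec R[t]/(f)$ to an affine curve over $R$ to which a given class extends, and whose fibrewise cohomology is locally constant. The use of Theorem~\ref{DL} to obtain such fibrations follows \cite{Ach}.

\subsection{A second order Frobenius equation}

For a matrix or column $Y$, let $Y^{(p)}$ be obtained by raising all entries to the $p$-th power, and let $\tau$ be the operator $y\mapsto y^{(p)}$. For $\Phi\in M_m(R)$, define $\V_\Phi\subseteq\A^m_R$ by
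\begin{equation}\label{eq}
y^{(p^2)}+\Phi\,y^{(p)}+y=0.
\end{equation}
For $m=1$ this is one of Abhyankar's equations \cite{Ab}. The scheme $\V_\Phi$ is finite free of degree $p^{2m}$ over $R$, and the Jacobian matrix of \eqref{eq} is the identity. So $\V_\Phi$ is \'etale, and it is a locally constant sheaf of $\F_p$-vector spaces of rank $2m$. Note that no condition is imposed on $\Phi$.

\begin{lema}\label{embed}
For every cover $B$ of $R$ there are $m\geq 1$ and $\Phi\in M_m(R)$ such that $\Spec B$ is isomorphic to an open and closed subscheme of $\V_\Phi$.
\end{lema}

\p Let $\mathbb W$ be the locally constant sheaf of $\F_p$-vector spaces freely generated by $\Spec B$. It suffices to embed $\mathbb W$ in some $\V_\Phi$. By descent, $\mathcal P=\mathbb W\ot_{\F_p}\cO$ comes from a finitely generated projective $R$-module. Choose a split embedding $\iota_0\colon\mathcal P\to\cO^m$.

The maps $w\mapsto\iota_0(w)^{(p)}$ and $w\mapsto\iota_0(w)^{(p^2)}$ on $\mathbb W$ are $\F_p$-linear, so they extend to $\cO$-linear maps $\iota_1,\iota_2\colon\mathcal P\to\cO^m$. If $X$ is the matrix of $\iota_0$ in a local basis of $\mathbb W$, then that of $\iota_1$ is $X^{(p)}$. Hence $\iota_1$ is injective on all fibres, and so it is a split embedding. We can therefore choose $\Phi$ with $\Phi\iota_1=-\iota_2-\iota_0$. Then $\iota_0$ embeds $\mathbb W$ in $\V_\Phi$. \cua

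\begin{cor}\label{Lp}
An $\F_p$-algebra satisfies {\rm (L)}.
\end{cor}

\p Embed $\Spec B$ in some $\V_{\bar\Phi}$ over $R/I$, lift $\bar\Phi$ to $\Phi\in M_m(R)$, and take for $R'$ a Galois extension which trivializes $\V_\Phi$. Then $R'/IR'$ trivializes $B$. \cua

\subsection{The ramification at infinity}

\begin{lema}\label{choice}
For each $m\geq 1$ there are $\Phi_\infty,C_1,C_2\in\GL_m(\overline\F_p)$ such that
$$C_1^{(p)}=-\Phi_\infty^{-1}C_1,\qquad C_2^{(p)}=-\Phi_\infty C_2,$$
and such that the $m^2$ entries of $(C_1^{(p)})^{-1}C_2$ are linearly independent over $\F_p$.
\end{lema}

\p Let $Z\subseteq\GL_m\times\GL_m$ be defined by $C_1(C_1^{(p)})^{-1}=C_2^{(p)}C_2^{-1}$. At a point of $Z$, the negative of this common value can serve as $\Phi_\infty$. The Lang map $C\mapsto C(C^{(p)})^{-1}$ is \'etale and surjective, and hence so is the projection $C_2\colon Z\to\GL_m$. The differential of $(C_1^{(p)})^{-1}C_2$ is $(C_1^{(p)})^{-1}dC_2$, so this map from $Z$ to $M_m$ is \'etale too. Its image is a nonempty open set, which cannot lie in the union of the finitely many hyperplanes defined over $\F_p$. \cua

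Let $Q\subseteq\GL_{2m}(\F_p)$ be the group of block matrices $\left(\begin{smallmatrix}1&X\\0&1\end{smallmatrix}\right)$ with $X\in M_m(\F_p)$.

\begin{lema}\label{swan}
Let $k\supseteq\overline\F_p$ be algebraically closed, let $e\geq1$ be prime to $p$, and put $N=(p-1)e$. Let $\Phi=u^{-N}\Phi'$, where $\Phi'\in M_m(k[[u]])$ has constant term $\Phi_\infty$. Then, in a suitable basis, the Galois group of $k((u))$ acts on $\V_\Phi$ with image $Q$, and every nontrivial character of $Q$ has Swan conductor $(p+1)e$.
\end{lema}

\p By successive approximation, there is $\Psi'\in\GL_m(k[[u]])$ with constant term $\Phi_\infty$ such that $\Psi'=\Phi'-u^{N(p+1)}(\Psi'^{-1})^{(p)}$. For $\Psi=u^{-N}\Psi'$ this says that $\Psi+(\Psi^{-1})^{(p)}=\Phi$, that is,
$$\tau^2+\Phi\tau+1=(\tau+\Psi)(\tau+\Psi^{-1}).$$
By Hensel's lemma, $C_1$ and $C_2$ lift to $U_1,U_2\in\GL_m(k[[u]])$ with $U_1^{(p)}=-\Psi'^{-1}U_1$ and $U_2^{(p)}=-\Psi'U_2$. Put $Y_1=u^eU_1$ and $Y_2=u^{-e}U_2$. Since $N+e=pe$, we have
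$$Y_1^{(p)}=-\Psi^{-1}Y_1,\qquad Y_2^{(p)}=-\Psi Y_2.$$

A column $y$ solves \eqref{eq} exactly when $(\tau+\Psi^{-1})y=Y_2c$ for some $c\in\F_p^m$. For $y=Y_1z$, the left hand side equals $Y_1^{(p)}(z^{(p)}-z)$. Hence the solutions are the columns $Y_1(c'+Zc)$ with $c',c\in\F_p^m$, where $Z$ is a fixed matrix satisfying
$$Z^{(p)}-Z=E,\qquad E=(Y_1^{(p)})^{-1}Y_2=u^{-(p+1)e}(U_1^{(p)})^{-1}U_2.$$
The Galois group acts by $Z\mapsto Z+X$ with $X\in M_m(\F_p)$, and so it acts on the pairs $(c',c)$ through $Q$.

By Lemma~\ref{choice}, each nontrivial $\F_p$-linear combination of the entries of $E$ has a pole of order exactly $(p+1)e$, and this number is prime to $p$. By Artin-Schreier theory, the corresponding character of the Galois group is nontrivial and has Swan conductor $(p+1)e$. In particular, the image is all of $Q$. \cua

\subsection{Extending a class to a curve}

\begin{prop}\label{curve}
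Let $R$ be a finitely generated $\F_p$-algebra, $f\in R[t]$ monic of degree $d\geq 1$, $S=R[t]/(f)$, and $\ell\neq p$ a prime. Then each $\xi\in H^2(S,\mu_\ell)$ is split by $S\ot R'$ for some cover $R'$ of $R$.
\end{prop}

\p We may extend the finite field of constants at will, since this replaces $R$ by a cover. In particular, we may identify $\mu_\ell$ with $\Z/\ell$. By Theorem~\ref{achinger}, there are a finite group $\Gamma$, a class $c\in H^2(\Gamma,\Z/\ell)$ and a $\Gamma$-torsor $P$ over $S$ such that $\xi$ is the characteristic class $c(P)$. If $\Spec S$ has several components, we take the product of the groups and the sum of the classes.

By Lemma~\ref{embed}, we have $P\subseteq\V_{\Phi_0}$ for some $\Phi_0\in M_m(S)$. Take $\Phi_\infty,C_1,C_2$ as in Lemma~\ref{choice}, and extend constants so that their entries lie in $R$. Choose $e$ prime to $p$ with $N=(p-1)e\geq d$. Division by $f$ gives a matrix
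$$\Phi=t^N\Phi_\infty+\Phi_1\in M_m(R[t]),\qquad \deg\Phi_1<d,\qquad\Phi\equiv\Phi_0\pmod f.$$

Let $\Inj(\Gamma,\V_\Phi)$ be the finite \'etale $\A^1_R$-scheme of injective maps from the set $\Gamma$ to $\V_\Phi$. The group $\Gamma$ acts freely on it by translation of the argument. Put
$$C=\Inj(\Gamma,\V_\Phi)/\Gamma.$$
This is finite \'etale over $\A^1_R$, and the $\Gamma$-torsor $\Inj(\Gamma,\V_\Phi)\to C$ has a characteristic class $\eta\in H^2(C,\Z/\ell)$ associated with $c$. The map $P\to\Inj(\Gamma,\V_\Phi)$ which sends $x$ to $(\gamma\mapsto x\gamma)$ is equivariant. It induces an $R$-morphism $s\colon\Spec S\to C$ with $s^*\eta=\xi$. So it suffices to split $\eta$ by a cover of $R$.

Let $\cL$ be the direct image of $\Z/\ell$ from $C$ to $\A^1_R$. It is obtained from $\V_\Phi$ by means of a fixed permutation representation $\rho$ of $\GL_{2m}(\F_p)$ over $\F_\ell$. Lemma~\ref{swan}, with $u=1/t$, shows that on every geometric fibre the Swan conductor of $\cL$ at $\infty$ is
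$$(p+1)e\,(\dim\rho-\dim\rho^Q).$$
Theorem~\ref{DL} therefore applies, and the Leray spectral sequence gives an exact sequence
$$H^2(R,R^0h_*\cL)\to H^2(C,\Z/\ell)\to H^1(R,R^1h_*\cL),$$
in which both direct images are finite and locally constant. The image of $\eta$ on the right is a torsor under a finite \'etale group, so it is split by a cover. Over this cover $\eta$ comes from the group on the left, and a further cover splits it by Theorem~\ref{achinger}. \cua

\begin{teo}\label{pteo}
Theorem~{\rm\ref{main}} holds for $\F_p$-algebras.
\end{teo}

\p By a limit argument, Proposition~\ref{reduction} and Corollary~\ref{Lp}, it is enough to check (S) for a nonzero finitely generated $\F_p$-algebra $R$. In the notation of (S), we have $\ell\neq p$. Let $d=\deg f$, and put
$$f_1(t)=a^df(t/a),\qquad S_1=R[t]/(tf_1).$$
Denote by $q$ and $q_1$ the maps from $\Spec S$ and $\Spec S_1$ to $\Spec R$. The section $t=0$ gives a decomposition $q_{1*}\mu_\ell=\mu_\ell\oplus\cG$.

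Since $f_1\equiv t^d$ modulo $a$, the fibres of $q_1$ over $V(a)$ consist of one point, so $\cG$ vanishes there. Since $f(0)$ is invertible in $R[1/a]$, we have $S_1[1/a]\cong R[1/a]\times S[1/a]$. Hence $\cG\cong q_*j_!\mu_\ell$. Thus $H^2(S,j_!\mu_\ell)$ is a direct summand of $H^2(S_1,\mu_\ell)$, compatibly with base change to covers of $R$. Now apply Proposition~\ref{curve} to $S_1$. \cua

\section{Lifting modulo the Jacobson radical}\label{rad}

Let $R$ be admissible and $J=J(R)$. Choose an integer $N\geq1$ which lies in all but finitely many maximal ideals. Each exceptional maximal ideal is comaximal with the intersection of the others. The Chinese remainder theorem then gives
\begin{equation}\label{prod}
R/J=B_1\times\dots\times B_r,
\end{equation}
where each $B_i$ is a field or a nonzero algebra over a finite prime field. Observe also that finite $R$-algebras are admissible.

\subsection{The proof of the main theorem}

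\begin{lema}\label{Lrad}
For every cover $B$ of $R/J$ there are a cover $R'$ of $R$ and an $R/J$-algebra homomorphism $B\to R'/JR'$.
\end{lema}

\p By taking tensor products, we may treat one factor of \eqref{prod} at a time, say $B_1$. There is a system of equations
\begin{equation}\label{system}
y_i^s=h_i(y_1,\dots,y_m),\qquad \deg h_i<s,\qquad 1\leq i\leq m,
\end{equation}
defining a cover of $B_1$, such that every $B_1$-algebra which trivializes this cover receives a homomorphism from $B\ot B_1$. For a field this follows from the primitive element theorem, and in prime characteristic from Lemma~\ref{embed}.

Over each of the other factors consider the system $g(y_i)=0$, $1\leq i\leq m$, where $g$ is a monic separable polynomial of degree $s$ over the prime field. Lift all coefficients to obtain a single system of the form \eqref{system} over $R$. It defines a finite free $R$-algebra which is \'etale modulo $J$, and hence \'etale. Take for $R'$ a Galois extension which trivializes this algebra. \cua

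The next lemma is a case of excision for \'etale cohomology (see \cite{BM}).

\begin{lema}\label{excision}
Let $R_0$ be a subring of a ring $R$, and let $I\subseteq R_0$ be an ideal of $R$. Then $\Spec R\setminus V(I)$ and $\Spec R_0\setminus V(I)$ are the same scheme $U$. If $j$ and $j_0$ are its two inclusions, then
$$H^n(R_0,j_{0!}\cG)\cong H^n(R,j_!\cG)$$
for all $n$ and every bounded complex $\cG$ on $U$ with torsion cohomology sheaves.
\end{lema}

\p The first assertion holds since $R_0[1/x]=R[1/x]$ for $x\in I$. For the second we may assume that $\cG$ is a sheaf. Let $g\colon\Spec R\to\Spec R_0$ be the natural map. We must show that $Rg_*j_!\cG$ vanishes on $V(I)$.

Let $O$ be the strict henselization of $R_0$ at a point of $V(I)$. The stalk in question is the cohomology of $j_!\cG$ over $R\ot_{R_0}O$. By flatness, $I\ot_{R_0}O$ is an ideal of both $O$ and $R\ot_{R_0}O$. It forms a henselian pair with $O$, and so also with $R\ot_{R_0}O$, by Theorem~\ref{hensel}(iii). The stalk is then zero by Theorem~\ref{hensel}(i). \cua

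\noindent{\bf Proof of Theorem~\ref{main}.} Let $\xi\in H^n(R,\cF)$. By \eqref{prod} and Theorem~\ref{pteo}, the restriction of $\xi$ to $R/J$ is split by a cover of $R/J$. By Lemma~\ref{Lrad}, we may replace $R$ by a cover and assume that $\xi$ vanishes on $R/I$, where $I$ is the ideal generated by the original radical. We still have $I\subseteq J(R)$, and $R/I$ contains the product $\Lambda$ of the prime fields of the $B_i$.

Let $R_0\subseteq R$ be the inverse image of $\Lambda$. Every element of $1+I$ has its inverse in $1+I$, so $I\subseteq J(R_0)$. Since $R_0/I=\Lambda$, the ring $R_0$ is semilocal.

The class $\xi$ lifts to $H^n(R,j_!j^*\cF)$, and by Lemma~\ref{excision} the lift comes from $H^n(R_0,j_{0!}j^*\cF)$. Theorem~\ref{semiteo} gives a cover $R_0'$ of $R_0$ which splits the latter class. Then the cover $R\ot_{R_0}R_0'$ of $R$ splits $\xi$. \cua

\subsection{The multiplicative group}

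For $\Gm$ a supplement is needed in degree two, because the Kummer sequence need not be exact on the \'etale site.

\begin{teo}\label{Gm}
Let $R$ be admissible and $n\geq2$. Then every torsion class in $H^n(R,\Gm)$ is split by a Galois extension of $R$.
\end{teo}

\p By induction on the order, it suffices to treat a class killed by a prime $p$. For any ring $B$, let $\cK_B$ be the complex $\Gm\stackrel{p}{\to}\Gm$ on $\Spec B$, placed in degrees $0$ and $1$. Our class lifts to some $\xi\in H^n(R,\cK_R)$. The two cohomology sheaves of $\cK_R$ are torsion, so for $n\geq3$ two applications of Theorem~\ref{main} split $\xi$.

Let $n=2$, and write $H(B)=H^2(B,\cK_B)$. By Theorem~\ref{gabber} there is an exact sequence
\begin{equation}\label{kummer}
0\to\Pic(B)/p\to H(B)\to\Br(B)[p]\to0.
\end{equation}
Hence $H(B)\cong H(B/I)$ for a henselian pair $(B,I)$, by Theorem~\ref{hensel}(ii).

\begin{claim}\label{pclaim}
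If $B$ is an $\F_p$-algebra, then every class in $H(B)$ is split by a cover of $B$.
\end{claim}

We use the method of henselian presentations, as in \cite{Ho}. Write $B$ as a quotient of a polynomial algebra over $\F_p$, and henselize this algebra along the kernel. The result is a filtered colimit of smooth algebras and has the same group $H$. So we may assume that $B$ is smooth over $\F_p$. Then $H(B)=H^1(B,\Gm/p)$, and there is an exact sequence
$$0\to\Gm/p\to Z\Omega^1\stackrel{1-C}{\longrightarrow}\Omega^1\to0,$$
where $Z\Omega^1$ is the sheaf of closed forms and $C$ is the Cartier operator \cite[III.4.14]{Mi}. The sheaf $Z\Omega^1$ is coherent through Frobenius, so that $H(B)=\Omega^1_B/(1-C)Z\Omega^1_B$.

It remains to split the class of a form $a\,db$. Adjoining a root $u$ of $u^{2p}+bu^p+u+1$ gives a cover in which $u$ is a unit and $du=-u^p\,db$. Thus $a\,db=c\,du/u$ for some $c$. After adjoining a root of $z^p-z=c$, this form equals $(1-C)(z^p\,du/u)$. The claim is proved.

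\smallskip

The image of $\xi$ in each $H(B_i)$ from \eqref{prod} is split by a cover. This is clear for a field. It follows from Claim~\ref{pclaim} in characteristic $p$, and from Theorem~\ref{pteo} in the other prime characteristics. Take $I$ and $R_0$ as in the proof of Theorem~\ref{main}. After passing to a cover, we may assume that $\xi$ vanishes in $H(R/I)$. Then it vanishes over the henselization of $R$ along $I$, and so it lifts to $H^2(R,j_!j^*\cK_R)$.

Since $j^*\cK_R=j_0^*\cK_{R_0}$, Lemma~\ref{excision} shows that $\xi$ comes from $H(R_0)$. For the semilocal ring $R_0$ and its covers, \eqref{kummer} identifies $H$ with $\Br[p]$. Proposition~\ref{key}, with $d=1$, finishes the proof. \cua

\section{Galois cohomology and the long exact sequences}\label{cons}

\subsection{Consequences}

In this subsection $R$ is a connected admissible ring and $\pi=\pi_1(R)$.

\begin{cor}\label{cd1}
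For every torsion sheaf $\cF$ on $\Spec\wR$ one has $H^n(\wR,\cF)=0$ for $n\geq2$. For every torsion sheaf $\cF$ on $\Spec R$ there is an exact sequence
$$\cdots\to H^n(\pi,\cF(\wR))\to H^n(R,\cF)\to H^{n-1}(\pi,H^1(\wR,\cF))\to H^{n+1}(\pi,\cF(\wR))\to\cdots.$$
In particular, $H^n(\pi,M)\cong H^n(R,M)$ for all $n$ and all finite $\pi$-modules $M$.
\end{cor}

\p A class over $\wR$ comes from a class with constructible coefficients over a finite subextension $R'$, which is admissible. By Theorem~\ref{main} it is split by a cover of $R'$, and every such cover maps to $\wR$. This gives the vanishing. The Hochschild-Serre spectral sequence of $\wR$ over $R$ therefore has only two nonzero rows, which yields the exact sequence. Finally, $H^1(\wR,M)=0$, as $\wR$ has no nontrivial connected covers. \cua

By Theorem~\ref{Gm}, the group $\Br(R)$ is the union of the relative Brauer groups which occur in the sequences of \cite{CHR}. For regular rings these sequences continue in the limit.

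\begin{cor}\label{chr}
If $R$ is noetherian and regular, then there is an infinite exact sequence
\begin{align*}
0&\to H^1(\pi,\U(\wR))\to\Pic(R)\to\Pic(\wR)^\pi\\
&\to H^2(\pi,\U(\wR))\to\Br(R)\to H^1(\pi,\Pic(\wR))\\
&\to H^3(\pi,\U(\wR))\to H^3(R,\Gm)\to H^2(\pi,\Pic(\wR))\to H^4(\pi,\U(\wR))\to\cdots.
\end{align*}
If $R$ is also semilocal, then $H^n(\pi,\U(\wR))\cong H^n(R,\Gm)$ for all $n$.
\end{cor}

\p For a regular ring $R'$, the groups $H^n(R',\Gm)$ with $n\geq2$ are torsion \cite[1.4]{Gr}. Hence $H^n(\wR,\Gm)=0$ for $n\geq2$ by Theorem~\ref{Gm}, and we apply the Hochschild-Serre spectral sequence again. If $R$ is semilocal, then $\Pic(\wR)=0$. \cua

\begin{cor}\label{proj}
Let $S$ be a connected finite $R$-algebra. Then the kernel $H$ of $\pi_1(S)\to\pi_1(R)$ is a projective profinite group.
\end{cor}

\p The fixed ring $\widetilde S^H$ is the image of $S\ot\wR$ in $\widetilde S$, so it is finite over $\wR$. Corollary~\ref{cd1} for $R$, applied to direct images, gives $H^n(\widetilde S^H,M)=0$ for $n\geq2$ and all finite $H$-modules $M$. Corollary~\ref{cd1} for $S$ gives $H^n(\widetilde S,M)=0$ for $n\geq1$, and hence $H^n(H,M)=H^n(\widetilde S^H,M)$. So $H$ has cohomological dimension at most one, which is equivalent to projectivity \cite[I.3.4, I.5.9]{Se}. \cua

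Theorem~\ref{main} also says something about every scheme.

\begin{cor}\label{local}
Let $X$ be a scheme, $\cF$ a torsion sheaf on $X$, and $\xi\in H^n(X,\cF)$ with $n\geq2$. Then each point of $X$ has a Zariski neighbourhood over which $\xi$ is split by a finite \'etale Galois covering. If $X=\Spec B$ and $N\geq1$, then a single such neighbourhood can be chosen to contain all of $\Spec B/NB$.
\end{cor}

\p Apply Theorem~\ref{main} to the local ring of the point, or to $(1+NB)^{-1}B$, and spread out the splitting extension. \cua

\subsection{Limits of the theorem}

\begin{exe}\rm
Some hypothesis on $R$ is needed. The complex points of the ring ${\mathbb C}[x,y,z]/(x^2+y^2+z^2-1)$ have the homotopy type of the $2$-sphere. This ring has only trivial covers, and its second cohomology with coefficients in $\Z/2$ is nonzero.
\end{exe}

\begin{exe}\rm
The bound $n\geq2$ is sharp. Let $R$ be the semilocalization of $\Z$ at $2$ and $3$, and let $j$ be the inclusion of its generic point. The function equal to $0$ at $(2)$ and to $1$ at $(3)$ defines a class in $H^1(R,j_!\Z/2)$. No cover splits it, because each connected component of a cover has points over both primes.
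\end{exe}

The last example shows that the neighbourhood in Corollary~\ref{local} has to depend on the class. In mixed characteristic the local rings are $K(\pi,1)$, but there may be no $K(\pi,1)$ Zariski neighbourhoods.

\begin{exe}\rm
Let $k$ be an uncountable algebraically closed field of characteristic $p$. Let $V=W(k)[\zeta_p]$, with uniformizer $\varpi$ and field of fractions $K$. We show that no open subscheme $U\subseteq\Spec V[x]$ which meets the special fibre is a $K(\pi,1)$.

The scheme $U$ is normal and has a $V$-point, and $\pi_1(V)=1$. So $\pi_1(U)$ is a quotient of the fundamental group of the geometric generic fibre, which is topologically finitely generated. Hence $H^2(\pi_1(U),\Z/p)$ is countable.

On the other hand, for $j\colon U_K\to U$ there is an exact sequence
$$H^1(U_K,\mu_p)\to H^0(U,R^1j_*\mu_p)\to H^2(U,\Z/p),$$
and $\U(K)/p$ has finite index in the first group. For $c\in V$, the function $1+\varpi cx$ is a unit near the special fibre, so it defines a section of $R^1j_*\mu_p$. Let $L$ be the field of fractions of the strict henselization at the generic point of the special fibre.

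Suppose that $\kappa y^p\equiv1+\varpi cx$ modulo $\varpi^2$, with $\kappa\in\U(K)$ and $y\in\U(L)$. After rescaling by elements of $K$, we may assume that $y$ is a unit, and then that $y\equiv1$ modulo $\varpi$, since $k$ is algebraically closed. Thus $y^p\equiv1$ modulo $\varpi^2$, which forces $c\equiv0$ modulo $\varpi$. It follows that distinct residues of $c$ give distinct sections modulo $\U(K)$. Therefore $H^2(U,\Z/p)$ is uncountable.
\end{exe}

\begin{thebibliography}{99}

\bibitem{Ab} S. S. Abhyankar, Nice equations for nice groups, \emph{Israel J. Math.} 88 (1994), 1--23.

\bibitem{Ach} P. Achinger, Wild ramification and $K(\pi,1)$ spaces, \emph{Invent. Math.} 210 (2017), 453--499.

\bibitem{AnG} A. E. Antony, Y. Ginosar, Actions of central Morita monoidal groupoids, and seven term exact sequences of all types, arXiv:2610.18101.

\bibitem{SGA4} M. Artin, A. Grothendieck, J.-L. Verdier, \emph{Th\'eorie des topos et cohomologie \'etale des sch\'emas} (SGA 4), Lecture Notes in Math. 269, 270, 305, Springer, 1972--1973.

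\bibitem{AG} M. Auslander, O. Goldman, The Brauer group of a commutative ring, \emph{Trans. Amer. Math. Soc.} 97 (1960), 367--409.

\bibitem{BM} B. Bhatt, A. Mathew, The arc-topology, \emph{Duke Math. J.} 170 (2021), 1899--1988.

\bibitem{BC} A. Bouthier, K. \v{C}esnavi\v{c}ius, Torsors on loop groups and the Hitchin fibration, \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 55 (2022), 791--864.

\bibitem{CHR} S. U. Chase, D. K. Harrison, A. Rosenberg, Galois theory and Galois cohomology of commutative rings, \emph{Mem. Amer. Math. Soc.} 52 (1965).

\bibitem{DFP} M. Dokuchaev, M. Ferrero, A. Paques, Partial actions and Galois theory, \emph{J. Pure Appl. Algebra} 208 (2007), 77--87.

\bibitem{DPP} M. Dokuchaev, A. Paques, H. Pinedo, Partial Galois cohomology and related homomorphisms, \emph{Quart. J. Math.} 70 (2019), 737--766; expanded version, arXiv:1804.03762.

\bibitem{DPPR} M. Dokuchaev, A. Paques, H. Pinedo, I. Rocha, Partial generalized crossed products and a seven-term exact sequence, arXiv:1908.05820.

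\bibitem{DPR} M. Dokuchaev, H. Pinedo, I. Rocha, Partial generalized crossed products, Brauer groups and a comparison of seven-term exact sequences, arXiv:2411.00494.

\bibitem{DR} M. Dokuchaev, I. Rocha, Partial generalized crossed products and a seven term exact sequence (expanded version), arXiv:2105.01268.

\bibitem{Fa} G. Faltings, $p$-adic Hodge theory, \emph{J. Amer. Math. Soc.} 1 (1988), 255--299.

\bibitem{Ga1} O. Gabber, Some theorems on Azumaya algebras, in: \emph{Groupe de Brauer}, Lecture Notes in Math. 844, Springer, 1981, 129--209.

\bibitem{Ga2} O. Gabber, Affine analog of the proper base change theorem, \emph{Israel J. Math.} 87 (1994), 325--335.

\bibitem{Gr} A. Grothendieck, Le groupe de Brauer II, in: \emph{Dix expos\'es sur la cohomologie des sch\'emas}, North-Holland, 1968, 67--87.

\bibitem{Ho} R. T. Hoobler, The Merkuriev-Suslin theorem for any semi-local ring, \emph{J. Pure Appl. Algebra} 207 (2006), 537--552.

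\bibitem{Hu} K. H\"ubner, Aspherical neighborhoods on arithmetic surfaces: the local case, \emph{Amer. J. Math.} 143 (2021).

\bibitem{La} G. Laumon, Semi-continuit\'e du conducteur de Swan (d'apr\`es P. Deligne), \emph{Ast\'erisque} 82--83 (1981), 173--219.

\bibitem{Mi} J. S. Milne, \emph{\'Etale cohomology}, Princeton University Press, 1980.

\bibitem{Mu} M. Musta\c{t}\u{a}, Jet schemes of locally complete intersection canonical singularities, \emph{Invent. Math.} 145 (2001), 397--424.

\bibitem{Schm} A. Schmidt, Rings of integers of type $K(\pi,1)$, \emph{Doc. Math.} 12 (2007), 441--471.

\bibitem{Scho} P. Scholze, $p$-adic Hodge theory for rigid-analytic varieties, \emph{Forum Math. Pi} 1 (2013), e1.

\bibitem{Se} J.-P. Serre, \emph{Galois cohomology}, Springer, 1997.

\bibitem{Stacks} The Stacks Project Authors, \emph{The Stacks Project}.

\bibitem{St} R. Strano, Principal homogeneous spaces over Hensel rings, \emph{Proc. Amer. Math. Soc.} 87 (1983), 208--212.

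\end{thebibliography}

\end{document}
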